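\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ii}{\mathcal{I}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\trdeg}{trdeg}
\title{The Strong Maximal Rank Conjecture\\ in Polynomially Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a general curve of genus $g$. The \emph{Strong Maximal Rank Conjecture} of Aprodu and Farkas predicts the dimension of the locus of linear series $(L,V)\in G^r_d(C)$ for which $\Sym^m V\to H^0(L^m)$ is not of maximal rank, whenever the Brill--Noether number satisfies $\rho<r-2$.

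We show that there is an absolute constant $K$ such that, for $r\geq K$ and $g\geq r^K$, every component of this locus has the predicted dimension. This holds for all $m$ and all $\rho<r-2$. Once $m$ and $r$ exceed an absolute constant, it covers the whole injective range and all of the divisorial cases. We also prove an analogue of the Gieseker--Petri theorem for hypersurfaces containing $C$.
\end{abstract}

\section{Introduction}

Let $C$ be a general complex curve of genus $g$, and let $G^r_d(C)$ be the variety of linear series $\ell=(L,V)$ of degree $d$ and dimension $r$ on $C$. By the Brill--Noether and Gieseker--Petri theorems, it is smooth of dimension
\[\rho:=g-(r+1)(g-d+r)\]
when $\rho\geq 0$, and $H^1(L^m)=0$ for $m\geq 2$. The dimensions of the source and target of the multiplication map $\nu_m(\ell)\colon \Sym^mV\to H^0(L^m)$ therefore differ by
\[\Delta:=\binom{m+r}{r}-(md+1-g).\]

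Using his theorem on hyperplane sections \cite{sec}, Larson \cite{mrc} proved that $\nu_m(\ell)$ is of maximal rank for \emph{general} $\ell$. To construct effective divisors on $M_g$, one needs to control \emph{every} $\ell$. This is the subject of the following conjecture \cite[Conjecture~5.4]{af}:

\begin{conj}[Strong Maximal Rank Conjecture]
If $0\leq\rho<r-2$ and $m\geq 2$, then
\[\Sigma_m(C):=\{\ell\in G^r_d(C):\nu_m(\ell)\text{ is not of maximal rank}\}\]
has dimension $\rho-1-|\Delta|$, and is empty when this number is negative.
\end{conj}

\begin{rem}
For $\rho<r-2$, every $\ell\in G^r_d(C)$ is very ample \cite[Theorem~0.1]{far}. The conjecture thus concerns the Hilbert functions of all nondegenerate embeddings $C\subset\pp^r$ of degree $d$.
\end{rem}

For $\rho=0$ the conjecture is Larson's theorem, and for $g-d+r\leq 1$ one has the normal generation theorem of Green and Lazarsfeld \cite{gl}. Beyond these cases, work has concentrated on $m=2$. Teixidor i Bigas \cite{tei} proved injectivity for $d\leq g+1$. The cases $(g,r,d)=(22,6,25)$ and $(23,6,26)$, which are used to show that $M_{22}$ and $M_{23}$ are of general type, were proved in \cite{fjp} and \cite{lotz}. See \cite{fo,cgz} for the relation to rank two bundles and for nonemptiness, and \cite{robu,lian} for components of the expected dimension.

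Here we treat all degrees $m$ and the full range of $\rho$, under a polynomial bound on the genus:

\begin{thm}\label{main}
There is an absolute constant $K$ with the following property. Let $r\geq K$, $g\geq r^K$, $0\leq\rho<r-2$, and $m\geq 2$, and let $C$ be a general curve of genus $g$. Then every irreducible component of $\Sigma_m(C)$ has dimension $\rho-1-|\Delta|$. In particular, if $|\Delta|\geq\rho$, then $\nu_m(\ell)$ is of maximal rank for every $\ell\in G^r_d(C)$.
\end{thm}

Because the bound is polynomial, it holds automatically in the cases of most interest. Indeed, $d\leq g+r$ when $\rho<r-2$, and $\binom{m+r}{r}$ exceeds any fixed power of $m+r$ once $\min(m,r)$ is large. Hence:

\begin{cor}
There is an absolute constant $K'$ such that the conclusion of Theorem~\ref{main} holds whenever $m,r\geq K'$, $0\leq\rho<r-2$, and $md+1-g\geq\binom{m+r}{r}^{1/2}$. This includes the whole injective range $\Delta\leq 0$, and all cases with $|\Delta|\leq\rho$.
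\end{cor}

The cases $|\Delta|=\rho$ are those in which the failure of maximal rank defines a virtual divisor on $M_g$. For these the corollary says that the failure locus is not dense. In the injective range we obtain more than a dimension count, and part of the result extends to much larger $\rho$:

\begin{thm}[Petri Theorem for Hypersurfaces]\label{petri}
Let $r\geq K$, $g\geq r^K$, $0\leq\rho\leq\sqrt g$, $m\geq2$, and $\Delta\leq 0$. For a general curve $C$ of genus $g$, the scheme
\[\{(\ell,[F]):\ell\in G^r_d(C),\ 0\neq F\in\ker\nu_m(\ell)\}\]
is smooth of dimension $\rho-1-|\Delta|$ at each point where $\ell$ is very ample and the hypersurface $F=0$ is smooth along $C$. If $\rho<r-2$, this holds at every point.
\end{thm}

We do not treat $r<K$ or $g<r^K$, and we have not computed $K$. Nor do we address whether $\Sigma_m(C)$ is nonempty when its expected dimension is nonnegative.

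Both theorems come from a statement about first order deformations. For a form $F$ of degree $m$ vanishing on $C\subset\pp^r$, consider
\begin{equation}\label{diff}
H^0(\oo_{\pp^r}(m))\oplus H^0(N_C)\to H^0(\oo_C(m)),\qquad (G,v)\mapsto G|_C+dF(v).
\end{equation}
If $\Sigma_m(C)$ is too large, then \eqref{diff} fails to be surjective for some $F$. We show that its cokernel is supported on the divisor along which $F$ is singular, and that this divisor imposes independent conditions on forms of degree $m$.

The difficulty is that the linear series is not ours to choose, so we cannot prescribe its degenerations. We show that we can nevertheless prescribe \emph{most} of the limit curve. The remaining part is arbitrary, and we use only bounds on its degree and genus. On the prescribed part we make many components cross each other. The resulting curve lies on many more hypersurfaces than $C$ does, and these supply the relations that control the cokernel.

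Several ingredients are borrowed. Attaching curves along $r+2$ points goes back to Sernesi \cite{ser} and is used throughout \cite{sec}. The use of crossings, and of the embedded points they create, is due to Hartshorne and Hirschowitz \cite{hh}. Lemma~\ref{stat} is the stationarity argument of Blomenhofer and Casarotti \cite{bc1,bc2}. Lemma~\ref{start} is a finite difference version of the cuspidal curve method of Eisenbud and Harris \cite{ehc}, with discrete Wronskians as in \cite{mv}. The count of zeros in Lemma~\ref{vanish} is in the spirit of \cite{ehp}.

The paper is organized as follows. Section~\ref{prelim} contains general lemmas. In Section~\ref{divisor} we prove the independence statement for divisors, and in Section~\ref{zero} we study the curves with $\rho=0$ from which our degenerations are built. The degenerations are constructed in Section~\ref{combs} and partially smoothed in Section~\ref{smooth}. Section~\ref{final} analyzes \eqref{diff} and proves the theorems.

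\medskip

\textit{Notational Conventions}: We write $R_m=H^0(\oo_{\pp^r}(m))$, and $I_m(X)\subset R_m$ for the forms vanishing on $X$. We put
\[M=\binom{m+r}{r},\qquad p=m+r,\qquad s=g-d+r,\qquad \chi=(r+1)d-(r-3)(g-1).\]
For a nonconstant map $f\colon B\to\pp^r$ from a smooth curve, $N_B^\vee$ is the kernel of $f^*\Omega_{\pp^r}\to K_B$; it is a subbundle of $R_1\otimes\oo_B(-1)$. Each $F\in I_m(B)$ gives $dF\in H^0(N_B^\vee(m))$. For $W\subset I_m(B)$, we write $\Sing_B(W)$ for the scheme of common zeros of the $dF$ with $F\in W$.

Generic points are geometric generic points. Specializations take place over discrete valuation rings, which we extend as needed. Let $\sigma$ be a nonzero tuple of rational sections of a line bundle on a family of nodal curves, and let $B$ be the normalization of a component of the special fiber. The \emph{leading term} $\sigma_B$ is obtained by rescaling $\sigma$ to be regular and nonzero at the generic point of $B$, and then restricting to $B$.

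\section{Some Preliminary Lemmas}\label{prelim}

We begin by showing that a general union of small subschemes nearly has maximal rank.

\begin{lm}\label{stat}
Consider $t$ irreducible $\PGL_{r+1}$-invariant families of subschemes of $\pp^r$. Let $X_1,\dots,X_l$ be independently general members of these families, with $X_i$ imposing $n_i\leq n$ conditions on $R_m$. Then $I_m(\bigcup X_i)$ is either zero or of dimension at most $M-\sum n_i+tn^2$.
\end{lm}
\begin{proof}
Identify $X_i$ with the subspace $I_m(X_i)^\perp\subset R_m^\vee$. Set aside $n$ members of each family, or all of them if there are fewer. We show that if the remaining subspaces are dependent, then the whole collection spans $R_m^\vee$.

Let $T$ be a remaining subspace which meets the span $S_0$ of the other remaining ones. For $i\leq n$, let $S_i$ be spanned by $S_0$ and $i$ reserved members of each family that was not exhausted. Since $1\leq\dim T\cap S_i\leq n$, we have $T\cap S_i=T\cap S_{i+1}$ for some $i$. By symmetry, $T\cap S_i$ is then unchanged when a summand of $S_i$ is replaced by a new general member of the same family. So $T\cap S_i$ depends only on $T$, and it does so equivariantly. Fixing $S_i$ and translating $T$, we find that $S_i$ contains the general translate of a nonzero subspace. As $R_m^\vee$ is irreducible, $S_i=R_m^\vee$.
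\end{proof}

\begin{lm}\label{poles}
Let $\mathcal L$ be a line bundle on a family of nodal curves with smooth generic fiber. Let $B$ be the normalization of a component of the special fiber, and suppose the degrees of $\mathcal L$ on the other components are nonnegative, with sum $\delta$. If $\sigma$ is a nonzero tuple of sections of $\mathcal L(D)$ on the generic fiber, with $D$ effective, then the polar divisor of $\sigma_B$, as a tuple of rational sections of $\mathcal L|_B$, has degree at most $\deg D+\delta$.
\end{lm}
\begin{proof}
Taking a general linear combination, we may assume $\sigma$ is a single section. We may also assume the total space is regular and the components $X_i$ of the special fiber are smooth. Write $\operatorname{div}\sigma=E+\sum v_iX_i$, where $v_B=0$ and $E\geq-\bar D$ is horizontal. Let $X^-$ be the union of the $X_i$ with $v_i<0$. Then
\[\delta\geq\deg\mathcal L|_{X^-}=E\cdot X^-+\sum(v_j-v_i),\]
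the sum being over nodes joining $X_i\subset X^-$ to $X_j\not\subset X^-$. All terms of this sum are positive. So the nodes on $B$ contribute at most $\delta+\bar D\cdot X^-$ to the poles of $\sigma_B$, while $E$ contributes at most $\bar D\cdot B$.
\end{proof}

We will also use two standard observations.

\begin{rem}\label{ks}
Let $f\colon B\to\pp^r$ be defined over an algebraically closed field $\kappa\supset\cc$, and let $\partial$ be a $\cc$-derivation of $\kappa$. Lifting $\partial$ locally to $\oo_B$ and applying it to $f$ gives a section $v_\partial\in H^0(N_B)$. For every form $G$ vanishing on $B$,
\begin{equation}\label{der}
dG(v_\partial)=-(\partial G)|_B.
\end{equation}
Thus $v_\partial=0$ only if $\partial$ kills the field of definition of $f(B)$. If $\partial$ kills the coordinates of $f(x)$, then $v_\partial(x)=0$, as one sees by choosing a lift which preserves the ideal of $x$.
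\end{rem}

\begin{rem}\label{wedge}
Let $\mathcal N$ be a vector bundle on $B$, and let $\theta\colon\mathcal N\to\oo_B(m)$ be a nonzero map, with kernel $\mathcal E$ and zero divisor $\Sigma$. For a line bundle $\eta$, the cokernel of
\[H^0(\mathcal N\otimes\eta)\to H^0(\eta(m)(-\Sigma))\]
injects into $H^1(\mathcal E\otimes\eta)$, and equals it if $H^1(\mathcal N\otimes\eta)=0$. Moreover, wedging with $\theta$ identifies $\mathcal E^\vee(\Sigma)$ with the subbundle of $(\wedge^2\mathcal N^\vee)(m)$ defined by $\Omega\wedge\theta=0$.
\end{rem}

\section{The Case of a Divisor}\label{divisor}

In this section we show that a divisor which moves almost freely in $\pp^r$ imposes independent conditions.

\begin{lm}\label{borel}
Let $m,r\geq 100$, and let $S\subset\Sym^m\cc^{r+1}$ be a subspace with $m\leq\dim S\leq M/p^{30}$. Then $\dim(\mathfrak{gl}_{r+1}\cdot S)-\dim S\geq 6r$.
\end{lm}
\begin{proof}
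Write $\delta$ for this difference. By semicontinuity we may assume $S$ is Borel fixed. We then regard $S$ as a set of monomials in $y_0,\dots,y_r$, closed under replacing a factor $y_j$ by $y_i$ for $i<j$. Let $S_{[i,j]}$ consist of those involving only $y_i,\dots,y_j$.

If $y_0u\in S_{[0,j]}$, then $y_ju\in\mathfrak{gl}_{r+1}\cdot S$. So for $j\geq1$, the number of monomials in $\mathfrak{gl}_{r+1}\cdot S$ but not in $S$ whose last variable is $y_j$ is at least
\[\big(\#S_{[0,j]}-\#S_{[1,j]}\big)-\big(\#S_{[0,j]}-\#S_{[0,j-1]}\big)=\#S_{[0,j-1]}-\#S_{[1,j]}.\]
Call $\alpha\in S_{[0,r-1]}$ \emph{extreme} if its image under the shift $y_i\mapsto y_{i+1}$ is not in $S$. The right side counts the extreme monomials in $S_{[0,j-1]}$. Hence each extreme monomial with last variable $y_i$ contributes $r-i$ to a lower bound for $\delta$.

Let $\beta$ be maximal with $y_\beta^m\in S$; then $\beta<r$. If $\beta=0$, all monomials of $S_{[0,r-1]}$ are extreme. At least $20$ of them involve only variables of index at most $r/2$, so $\delta\geq 10r$.

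Suppose $\beta\geq1$. We claim $\delta\geq m(r-\beta-1)$. For this we may assume $\beta\leq r-2$. Shifting the monomials $y_0^iy_1^{m-i}$ with $1\leq i\leq m$ as far as possible inside $S$ gives $m$ extreme monomials in $S_{[0,\beta+1]}$, which proves the claim. If $\delta<6r$, it follows that $\beta\geq r/2$ and
\[\dim S\geq\binom{\beta+m}{m}\geq\frac Mp\left(1+\frac{2m}{r}\right)^{-(r-\beta-1)}\geq\frac{M}{p}\exp(-12),\]
contrary to hypothesis.
\end{proof}

\begin{prop}\label{indep}
Let $m,r\geq100$. Let $C$ be the generic member of an irreducible subvariety $Z$ of the Hilbert scheme of smooth curves in $\pp^r$, with $\dim Z\geq h^0(N_C)-r$. If $D\subset C$ is an effective divisor of degree $e\leq M/p^{30}$ with $H^1(N_C(-D))=0$, then $D$ imposes independent conditions on $R_m$.
\end{prop}
\begin{proof}
Otherwise we may take $D=\sum_{i=1}^n\mu_ix_i$ to be minimal dependent, with $\mu_1\geq\dots\geq\mu_n$. Then $e\geq m+2$, and $D$ imposes $e-1$ conditions. Work in an affine chart containing $D$. Choose generic local parameters at the $x_i$, and let $j_i$ be the resulting jet, an $r$-tuple of polynomials modulo $t^{\mu_i}$.

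Let $D_l=\sum_{i\leq l}\mu_ix_i$. By Remark~\ref{ks}, the derivations of $\cc(Z)$ give a subspace of codimension at most $r$ in $N_C|_{D_l}$. Changes of local parameter give all tangential fields vanishing at the $x_i$. Therefore
\begin{equation}\label{jets}
\sum_{i\leq l}c_i\leq l+r,\qquad\text{where}\quad c_i:=r\mu_i-\trdeg(j_i/j_1,\dots,j_{i-1}).
\end{equation}

Let $I'\subset I_m(D)$ consist of the forms all of whose partial derivatives vanish on $D$, and put $\delta=\dim I_m(D)/I'$. Let $\lambda\neq0$ be a functional on $\oo_D$ which kills $R_m$. By minimality $\lambda$ kills no nonzero ideal, so it defines a perfect pairing of $\Omega_{\pp^r}|_D$ with $T_{\pp^r}|_D$. Applying a derivation $\partial$ to the identities $\lambda(G(j))=0$ shows that $\lambda(dG(\partial j))=0$ for all $G\in I_m(D)$. So \eqref{jets} gives
\begin{equation}\label{upper}
\delta\leq n+r.
\end{equation}

Call $i$ \emph{bad} if $c_i\geq3$, and choose $l\geq0$ maximizing $\#\{\text{bad }i\leq l\}-l/2$. By \eqref{jets} we have $(l+r)/3\geq l/2$, so $l\leq2r$. At most half of the indices in any interval $(l,l']$ are bad. Since the $\mu_i$ decrease, the good indices $i>l$ carry at least half of $e':=\sum_{i>l}\mu_i$.

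Let $\pi\colon\af^r\to\af^{r-2}$ be a general linear projection. For good $i$, the locus of $j_i$ over the earlier jets has a conormal space of dimension at most $2$. This space restricts injectively to the jets with values in $\ker\pi$, so $\pi(j_i)$ is generic over the earlier jets. Thus the $\pi(j_i)$, for good $i>l$, are independent generic jets over $j_1,\dots,j_l$.

We claim that the vanishing of all partials on these jets imposes at least $6\cdot e'/2$ conditions on the polynomials in $I_m(D_l)$ pulled back by $\pi$. Specialize them to general jets in a linear subspace $z_1=\dots=z_6=0$. For each $h\leq6$, consider the polynomials $z_hH\in I_m(D_l)$, where $H$ involves only the remaining $r-8$ variables. These $H$ form a space of dimension at least $M/p^9-e\geq e$. In characteristic zero, general jets impose independent conditions on any linear system of dimension at least their total length \cite{cm}. Taking the partial derivative in $z_h$ proves the claim.

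If $e'>0$, then $D_l$ is independent, so $I'$ has codimension at least $(e-e')+3e'$ in $R_m$. Hence $\delta>2e'$. But \eqref{upper} gives $\delta\leq e'+3r$. So in all cases $e'<3r$, and $\delta<6r$. This contradicts Lemma~\ref{borel} for $S=I_m(D)^\perp$, since $(I')^\perp=\mathfrak{gl}_{r+1}\cdot S$.
\end{proof}

\section{\boldmath Curves with $\rho=0$}\label{zero}

From now on, $A$ is a large absolute integer and $\min(m,r)$ is large in terms of $A$. We set
\[b=p^A,\qquad k=b/p^5,\qquad q_0=b/p^{16}.\]
In particular, $M$ exceeds any fixed power of $b$.

A \emph{frame} is an ordered set of $r+2$ points in linear general position. A \emph{branch of weight $w$} is a stable map $f\colon(T,\Gamma)\to\pp^r$ of degree $rw$ and genus $(r+1)(w-1)$, whose $r+2$ marked points $\Gamma$ map to a frame, and for which $f^*T_{\pp^r}(-\Gamma)$ has no cohomology.

The space of branches with a given frame is \'etale over the stack of prestable pointed curves. It is therefore smooth of dimension $3(r+1)w-2(r+2)$, and the general member of each component is a nondegenerate map from a general curve, with $\rho=0$. By \cite{ehi} such maps form one irreducible family, so the space of branches is irreducible. We call the image of its general member a \emph{general curve of weight $w$}. The following are branches:
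\begin{itemize}
\item A general curve of weight $w$ with any frame on it, or any stable map of genus $0$ and degree $r$ whose marked points map to a frame. In both cases $H^1(f^*T_{\pp^r})=0$ and $H^0(f^*T_{\pp^r})=\mathfrak{pgl}_{r+1}$, which maps isomorphically to $T_{\pp^r}|_\Gamma$.
\item The result of gluing one branch, along its marked points, to $r+2$ smooth unmarked points of another.
\item A union of $w$ branches of weight $1$ with the same frame, joined at each point of the frame by a contracted genus $0$ tree carrying one marked point.
\end{itemize}
In the last two cases, $f^*T_{\pp^r}(-\Gamma)$ is an extension of sheaves with no cohomology.

We need an interpolation statement which holds for all divisors, not just general ones.

\begin{lm}\label{interp}
Let $Y$ be a general curve of weight $w\geq p^3$. Then $H^1(N_Y(-D))=0$ for every effective divisor $D$ of degree at most $w/p^3$.
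\end{lm}
\begin{proof}
Put $e=\lfloor w/p^3\rfloor$, and suppose $0\neq\sigma\in H^0(K_Y\otimes N_Y^\vee(D))$. Specialize $Y$ to $X=\Lambda\cup T_1\cup\dots\cup T_{w-1}$, where $\Lambda$ is a rational normal curve and each $T_j$ is a general rational normal curve through $r+2$ general points of $\Lambda$. The first attaching point of $T_j$, together with the direction of $T_j$ there, is a general point $u_j\in\pp N_\Lambda$.

Suppose $T_j$ is disjoint from the limit of $D$. The bundle $\omega_X\otimes N_X^\vee|_{T_j}$ is a subsheaf of $\oo_{\pp^1}(r)\otimes\oo_{\pp^1}(-r-2)^{r-1}$, so it has no sections. Hence $\sigma$ has larger valuation along $T_j$ than along $\Lambda$; otherwise $\sigma_{T_j}$ would be such a section. When normalized along $\Lambda$, then, $\sigma$ is regular near $T_j$ and vanishes on $T_j$. Thus $\sigma_\Lambda$ is regular as a section of $K_\Lambda\otimes N_X^\vee|_\Lambda$ at $\Lambda\cap T_j$. In particular it annihilates $u_j$.

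At most $e$ of the $T_j$ meet the limit of $D$, and $\omega_X(-1)$ has degree $0$ on every $T_j$. By Lemma~\ref{poles}, $\sigma_\Lambda$ has at most $e(r+3)$ poles as a section of $K_\Lambda\otimes N_\Lambda^\vee\simeq\oo_{\pp^1}(-r-4)^{r-1}$. We obtain a nonzero $(r-1)$-tuple of polynomials of degree at most $e(r+3)$ annihilating $w-1-e$ of the general points $u_j$. This is impossible, since $w-1-e\geq(r-1)(e(r+3)+1)$.
\end{proof}

A \emph{block} is a general curve of weight $b$; it has degree $rb$ and genus $\gamma:=(r+1)(b-1)$. Put $a=\lfloor m/10\rfloor$. Since $\binom{r+a-1}{r}>arb$, Larson's theorem \cite{mrc} shows that $R_{a-1}\to H^0(\oo_Y(a-1))$ is surjective for a block $Y$. Hence $\ii_Y$ is $a$-regular, and $N_Y^\vee(a)$ is globally generated.

By Lemma~\ref{interp}, the space of tuples $(Y,Y',x_1,\dots,x_{q_0})$, where $Y$ and $Y'$ are blocks and the $x_i$ are distinct points on both, is smooth. A \emph{crossed pair} is a general member of the component containing the locus $Y=Y'$. This component is invariant under $\PGL_{r+1}$ and under permutations of the $x_i$. Deforming $Y$ along a nowhere vanishing section of $N_Y(-\sum x_i)$, we see that the two curves of a crossed pair meet only at the \emph{crossing points} $x_i$, and have distinct tangent lines there.

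\begin{lm}\label{pair}
Let $Y\cup Y'$ be a crossed pair.
\begin{enumerate}
\item It imposes $2(mrb+1-\gamma)-q_0$ conditions on $R_m$.
\item The image of $I_m(Y\cup Y')\to H^0(N_Y^\vee(m))$ has codimension at most $rq_0$.
\item If $\Sigma\subset Y$ and $\Sigma'\subset Y'$ are effective divisors of degree at most $b$, then the vanishing of $dF$ on both imposes at least $2(\deg\Sigma+\deg\Sigma')$ conditions on $F\in I_m(Y\cup Y')$.
\end{enumerate}
\end{lm}
\begin{proof}
The ideal sheaves of $Y,Y',\Sigma,\Sigma'$ are $a$-regular. A tensor product of their linear resolutions is exact away from a set of dimension at most one. So a product of at most four of them is $4a$-regular \cite[Example~1.8.7]{pag}, as is any ideal sheaf containing such a product with finite colength. All these sheaves therefore have no higher cohomology in degree $m$.

Applying this to $\ii_{Y\cup Y'}\supset\ii_Y\ii_{Y'}$ gives the first assertion. For the second, apply it to the kernel of the surjection $\ii_Y\ii_{Y'}\to N_Y^\vee(-\sum x_i)$, which contains $\ii_Y^2\ii_{Y'}$. For the third, apply it to the kernel of $\ii_{Y\cup Y'}\to\Omega_{\pp^r}|_\Sigma\oplus\Omega_{\pp^r}|_{\Sigma'}$, which contains $\ii_Y\ii_{Y'}\ii_\Sigma\ii_{\Sigma'}$. At each point, $Y\cup Y'$ has $r-2$ local equations with independent differentials. So the image of this last map has length at least $(r-2)(\deg\Sigma+\deg\Sigma')/2$.
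\end{proof}

\begin{lm}\label{block}
Let $Y$ be a block, and let $\Gamma\subset Y$ be $r+2$ very general points. Let $E=D+\sum_{x\in\Gamma}n_xx$, where $D$ is any effective divisor of degree at most $k$, and the $n_x$ are any integers with sum $k$.
\begin{enumerate}
\item We have $H^0(K_Y(E)\otimes N_Y^\vee)=0$.
\item Let $W\to H^0(N_Y^\vee(m))$ be a linear map with cokernel of dimension at most $k$, and let $\theta\colon N_Y\otimes W\to\oo_Y(m)$ be the induced map. Then no nonzero section $\Omega$ of $K_Y(E)\otimes\wedge^2(N_Y\otimes W)^\vee(m)$ satisfies $\Omega\wedge\theta=0$.
\end{enumerate}
\end{lm}
\begin{proof}
Fix the $n_x$ and specialize all points of $\Gamma$ to one point. By Lemma~\ref{interp} and the properness of symmetric products, for very general $\Gamma$ we have
\begin{equation}\label{twist}
H^1(N_Y(-E-D'))=0\quad\text{for all $D$ as above and all effective $D'$ of degree $\leq 2k+1$.}
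\end{equation}
This proves the first assertion.

Since $N_Y^\vee(a)$ is globally generated, the sections of $N_Y^\vee(m)$ surject onto any divisor of degree $k+1$. So the zero divisor $\Sigma$ of $\theta$ has degree at most $k$. Put $\eta=\oo_Y(-E-\Sigma)$. By Remark~\ref{wedge} and Serre duality, it suffices to show that a functional $\xi$ on $H^0(\eta(m))$ which kills the image of $H^0(N_Y\otimes\eta)\otimes W$ also kills $H^0(\eta(m)(-\Sigma))$.

The pairing of $H^0(N_Y\otimes\eta)$ with $H^0(N_Y^\vee(m))$ defined by $\xi$ has rank at most $k$. Let $T_0\subset H^0(N_Y\otimes\eta)$ be its kernel. A nonzero $v\in T_0$ has a zero divisor $Z_v$ of degree at most $arb$, and defines a surjection $N_Y^\vee(m)\to\eta(m)(-Z_v)$. By contraction with $v$, the kernel of this surjection is generically generated by $(\wedge^2N_Y^\vee)(m)\otimes\eta^{-1}$, and hence by copies of the nonspecial line bundle $\eta^{-1}(m-2a)$. So the kernel has no $H^1$, and $\xi$ kills $H^0(\eta(m)(-Z_v))$.

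Let $Z_0$ be the divisor of common zeros of $T_0$. For two general $v,v'\in T_0$ we have $Z_v\cap Z_{v'}=Z_0$, and $\eta(m)(Z_0-Z_v-Z_{v'})$ is nonspecial. Hence $\xi$ kills $H^0(\eta(m)(-Z_0))$. By \eqref{twist}, $\deg Z_0\leq k$, and $H^0(N_Y\otimes\eta)$ surjects onto $N_Y\otimes\eta|_{Z_0}$. Modulo $H^0(\eta(m)(-Z_0))$, every section of $\eta(m)(-\Sigma)$ therefore lies in the image of $H^0(N_Y\otimes\eta)\otimes W$, and so is killed by $\xi$.
\end{proof}

\section{Construction of Combs}\label{combs}

Until the proofs of the theorems, we assume
\begin{equation}\label{range}
0\leq\rho\leq\sqrt g\qquad\text{and}\qquad M/p^3\leq g\leq p^3M.
\end{equation}
We fix an irreducible $\PGL_{r+1}$-invariant variety $Z$ of smooth nondegenerate curves of degree $d$ and genus $g$ in $\pp^r$ which dominates $M_g$. Thus $\dim Z\geq\chi-\rho$. We write $C$ for its generic member, and $\bar Z$ for its closure in the space of stable maps. The exponent $O(1)$ always denotes an absolute constant \emph{independent of $A$}.

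A \emph{comb} with $J$ \emph{teeth} of weight $w$ is a stable map $X_0\cup T_1\cup\dots\cup T_J$ of degree $d$ and genus $g$, with $Jw\leq s$, of the following form. The \emph{handle} $X_0$ is connected, and the $T_j$ are branches of weight $w$, attached along their marked points to distinct smooth points of $X_0$ on a single component $\Lambda$. The \emph{defect} of the comb is $u=s-Jw+\rho+1$.

The handle has degree $d_0=r(s-Jw+1)+\rho$ and genus $g_0=(r+1)(s-Jw)+\rho$, both at most $pu$. Its source becomes stable after adding $3d_0$ marked points, and $h^0(T_{\pp^r}|_{X_0})\leq(r+1)(d_0+1)+g_0$. So handles depend on at most $p^3u$ parameters. Each tooth contributes $3(r+1)w$ to $\chi$, and the handle contributes at least $\rho$. Hence
\begin{equation}\label{dimz}
\dim Z\geq3(r+1)wJ.
\end{equation}

\begin{lm}\label{start}
$\bar Z$ contains a comb with teeth of weight $1$ and defect at most $p^{O(1)}(\rho+1)$.
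\end{lm}
\begin{proof}
For general $x_1,\dots,x_g\in\cc$, consider the nodal curve obtained from $\pp^1$ by gluing each $x_i$ to $x_i+1$. Since $Z$ dominates $M_g$, some map in $\bar Z$ has this curve as its stable model. Since $Z$ is invariant, we may rescale a basis of the linear series before taking the limit, and so assume that the map is nondegenerate on the main component $\pp^1$.

Write the map on this component as a vector $\varphi(t)$ of coprime polynomials. Then multiply $\varphi$ by $t-x_i$ for each $i$ such that the curve lying over the $i$th node has positive degree. Now $P(t)=\prod(t-x_i)$ divides $\varphi(t)\wedge\varphi(t+1)$. Moreover $\deg\varphi\leq d$, and at most $d-\deg\varphi$ rational trees are attached at other points of $\pp^1$.

Write $\Cas(\varphi)=\varphi(t)\wedge\dots\wedge\varphi(t+r)$. Such a determinant is nonzero when the entries of the vector are linearly independent, even if $0,\dots,r$ are replaced by any distinct shifts. Indeed, its leading coefficient is a nonzero multiple of that of the Wronskian. The shifts of $P$ are pairwise coprime, so
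\begin{align*}
\Cas(\varphi)&=y(t)\,P(t)\cdots P(t+r-1),\\
\varphi(t+1)\wedge\dots\wedge\varphi(t+r)&=\psi(t)\,P(t+1)\cdots P(t+r-1)
\end{align*}
for a polynomial $y\neq0$ and a polynomial covector $\psi$. A wedge of $j$ shifts of $\varphi$ has degree at most $j(\deg\varphi-j+1)$. Therefore
\[\deg y\leq\rho,\qquad d-\deg\varphi\leq\rho,\qquad\deg\psi\leq n:=r+s+\rho.\]
The matrix $\langle\psi(t+i),\varphi(t+j)\rangle_{0\leq i,j\leq r}$ is triangular, with diagonal entries $\pm y(t+i)P(t+i)$. It follows that
\begin{align}
\Cas(\psi)&=\pm P(t+r)\,y(t+1)\cdots y(t+r),\label{cas}\\
\psi(t-1)\wedge\dots\wedge\psi(t-r)&=\pm y(t-1)\cdots y(t-r+1)\,\varphi(t).\label{inv}
\end{align}

Let $U\in\operatorname{Gr}(r+1,\cc[t]_{\leq n})$ be the span of the entries of $\psi$. By \eqref{cas}, $U$ determines the $x_i$ up to finitely many choices. Letting the $x_i$ vary, we get an irreducible family of such $U$ of dimension at least $g$, that is, of codimension at most $r\rho$.

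Let $Q$ be a general polynomial of degree $s-r\rho$. Every Schubert class of codimension at most $r\rho$ restricts to a nonzero Schubert class on $\operatorname{Gr}(r+1,Q\cdot\cc[t]_{\leq r+(r+1)\rho})$. So the closure of our family meets this smaller Grassmannian. Using the invariance of $Z$, we obtain a one-parameter family of our stable maps in which $\psi$ tends to $Q\psi'$, where $\psi'$ has independent entries of degree at most $r+(r+1)\rho$. The limit $X\in\bar Z$ is given on the main component by $\varphi'=\psi'(t-1)\wedge\dots\wedge\psi'(t-r)$. This is nondegenerate, by the same triangularity argument.

Call a root $z$ of $Q$ \emph{good} if the following conditions hold:
\begin{itemize}
\item $z+\zz$ contains no zero of $\Cas(\psi')$, no limit of zeros of $y$, and no limit of attaching points of the trees mentioned above;
\item $\varphi'(z),\dots,\varphi'(z+r+1)$ form a frame.
\end{itemize}
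The second condition is the nonvanishing of $r+2$ nonzero polynomials of degree at most $p^{O(1)}(\rho+1)$. As the roots of $Q$ are distinct modulo $\zz$, all but $p^{O(1)}(\rho+1)$ of them are good.

Let $z$ be good. By \eqref{cas}, exactly one $x_i$ tends to each of $z,\dots,z+r$, and no other tends to a point of $z+\zz$. For these $i$ no curve lies over the node, because $\varphi(x_i)=0$ would force $y(x_i-r)=0$. By \eqref{inv}, the map acquires simple base points at $z+1,\dots,z+r$, and none at $z$ or $z+r+1$. So $X$ has a tree of degree $1$ over each of $z+1,\dots,z+r$. The $r+1$ nodes join these trees in a chain, and join the ends of the chain to the main component at $z$ and $z+r+1$. The union of the trees has genus $0$ and degree $r$, and meets the rest of $X$ along a frame. It is therefore a tooth of weight $1$.
\end{proof}

Next we show that most teeth can be moved at will. By a \emph{stem} we mean a general curve of weight $p^5$. By Lemma~\ref{interp}, there is a stem through any given frame and a second, general, frame.

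\begin{prop}\label{comb}
$\bar Z$ contains a comb of defect at most $b^3(\rho+1)$, each tooth of which consists of a stem attached to the handle, and a block $Y$ attached to the stem at $r+2$ very general points $\Gamma_Y\subset Y$. We may take the blocks to be independently very general. Alternatively, we may take them to form independently very general crossed pairs.
\end{prop}
\begin{proof}
Suppose $\bar Z$ contains a comb with $J$ teeth of weight $w$ and defect $u$. Near this comb, the locus in $\bar Z$ where the attaching nodes persist is defined by $(r+2)J$ equations. Take a general point of one of its components, and fix the handle $X_0\supset\Lambda$ of that point. By \eqref{dimz}, we obtain a family of combs in $\bar Z$ with handle $X_0$, of dimension at least
\[J\big(3(r+1)w-(r+2)\big)-p^3u.\]

Let $\mathcal B$ be the closure of the space of branches of weight $w$ with attaching points on $\Lambda$. It is proper and irreducible, of dimension $3(r+1)w-(r+2)$. The closure of our family thus has image of codimension at most $p^3u$ in $\mathcal B^J$. Adding the factors one at a time and comparing dimensions, we see that it surjects onto a product of at least $J-p^3u$ factors.

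We can therefore prescribe these teeth and their attaching points arbitrarily, and still find a corresponding map in $\bar Z$. Where attaching points coincide, this map has a contracted genus $0$ tree. The other teeth may degenerate. We absorb them into the handle, together with any prescribed teeth which share an attaching point with them.

Put $w=b+p^5$. First apply this to the comb of Lemma~\ref{start}. Divide the teeth we may prescribe into groups of $w$, and attach the members of each group at a common general frame on $\Lambda$. Each group which is not absorbed becomes a tooth of weight $w$. Then apply it to the resulting comb, prescribing stems and blocks as in the statement, attached at general frames on $\Lambda$. If one block of a crossed pair is absorbed, we absorb the other as well. Each of the two steps multiplies the defect by at most $p^{O(1)}b$.
\end{proof}

We call a quantity \emph{small} if it is at most $p^{O(1)}g/b$. We write $x\lesssim y$ if $x-y$ is small, and $x\approx y$ if $|x-y|$ is small. By \eqref{range}, $b^{O(1)}(\rho+1)$ is small. Since $A$ is large, the small quantities that occur below are less than $M/p^{30}$. For the combs of Proposition~\ref{comb} we have $g/(p^2b)\leq J\leq g/b$, and
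\[d\approx Jrb,\qquad g\approx J\gamma,\qquad\chi\approx3(r+1)wJ.\]

\begin{cor}\label{delta}
If $I_m(C)\neq0$, then $\Delta\gtrsim0$.
\end{cor}
\begin{proof}
Some nonzero form vanishes on $J$ independently general blocks. By Lemma~\ref{stat}, we have $0\lesssim M-J(mrb+1-\gamma)\approx\Delta$.
\end{proof}

\section{Partial Smoothing of a Comb}\label{smooth}

In this section we assume $I_m(C)\neq0$. We fix a set $\Pi$ of $\max(0,\Delta-r)$ very general complex points of $\pp^r$. We then fix a comb $X^\circ\in\bar Z$ of defect $u$ as in Proposition~\ref{comb}, whose $J$ blocks form crossed pairs. It has $q=Jq_0/2$ crossing points. Note that $q\geq M/p^{22}$, so $q$ is much larger than our small quantities. Our first task is to smooth most nodes of $X^\circ$ while keeping the crossings.

At the $i$th crossing point, choose affine coordinates $\af^2\times\af^{r-2}$ such that the two tangent lines span $\af^2$. \'Etale locally at $X^\circ$, each stable map has a unique pair of points near the two preimages with the same projection to $\af^2$. Let $\tau_i\in\af^{r-2}$ be the difference of their images. The curves in $Z$ are embedded, so $\tau_i\neq0$ on $Z$.

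In the closure of the graph of $([\tau_i])\colon Z\to(\pp^{r-3})^q$, the locus $\tau_1=\dots=\tau_q=0$ is locally defined by $q$ equations. Let $(X,\xi_1,\dots,\xi_q)$ be the generic point of one of its components through a point over $X^\circ$. By \eqref{dimz},
\begin{equation}\label{low}
\trdeg(X,\xi)\geq3(r+1)wJ-q.
\end{equation}
The handle, stems and blocks of $X^\circ$ are joined at $2(r+2)J$ nodes. Suppose $x$ of these persist in $X$. On the locus of stable maps where all of them persist, the equations $\tau_i=0$ are independent even when the handle and stems are fixed, by Lemma~\ref{interp}. So these equations define a locus of dimension at most $p^3u+3(r+1)wJ-2(r+2)J-(r-2)q$. Each node is defined by one equation, so
\begin{equation}\label{up}
\trdeg(X)\leq p^3u+3(r+1)wJ-x-(r-2)q.
\end{equation}
Comparing \eqref{low} and \eqref{up}, we get $x\leq p^3u$ and
\begin{equation}\label{tr}
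\trdeg(X)\gtrsim\chi-(r-2)q,\qquad\trdeg(\xi/X)\gtrsim(r-3)q.
\end{equation}

Let $f\colon B\to\pp^r$ be the normalization of the component of $X$ whose specialization contains $\Lambda$. This specialization contains all but $x$ teeth. We discard the crossed pairs which it does not contain, and keep the letters $J$ and $q$ for what remains; all the approximate relations above stay valid. The degree and genus of $B$ satisfy $d_B\approx d$ and $g_B\approx g$. Most blocks have multiplicity one in the image cycle of $X^\circ$, so $f$ is birational onto its image. Given $f(B)$, the map $X$ therefore depends on a small number of parameters, and
\begin{equation}\label{trb}
\trdeg(f(B))\gtrsim\chi-(r-2)q.
\end{equation}
Let $D_\times\subset B$ be the divisor of the $2q$ preimages of the crossing points. A form takes the same value at the two preimages of each crossing point, so Corollary~\ref{delta} gives
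\begin{equation}\label{ib}
\dim I_m(B\cup\Pi)\geq M-\#\Pi-(md_B+1-g_B)+q\gtrsim q.
\end{equation}

Let $U\subset R_m$ be the space of forms vanishing on $\Pi$ and on all blocks. Subspaces of $I_m(B\cup\Pi)$ specialize to subspaces of $U$. For a crossed pair, let $Q_{Y,Y'}$ be the image of $I_m(Y\cup Y')$ in $H^0(N_Y^\vee(m))\oplus H^0(N_{Y'}^\vee(m))$; its dimension is at most $p^3b$. Divide the pairs into $p^{20}$ \emph{groups}, each containing at most $J/p^{20}$ pairs.

\begin{lm}\label{post}
We have $\dim U\approx q$. The forms in $U$ singular at $j$ given crossing points form a space which is zero or of dimension $\lesssim q-2j$. For each group, the map from $U$ to the direct sum of the $Q_{Y,Y'}$ in that group has small cokernel.
\end{lm}
\begin{proof}
By Lemma~\ref{pair}, the expected dimension of $U$ is
\[M-\#\Pi-J(mrb+1-\gamma)+q\approx q.\]
Apply Lemma~\ref{stat} to the following families: points; crossed pairs with double points at $i$ of their crossing points, for $0\leq i\leq q_0$; and the schemes defined by $\ii_Y^2\cap\ii_{Y'}^2$. The error term is $b^{O(1)}$, so it is small. By Lemma~\ref{pair}, $i$ double points add at least $2i$ conditions to a pair, which gives the first two assertions. The last follows because the dimensions of the $Q_{Y,Y'}$ in a group add up to at most $Jb/p^{17}\leq q/2$.
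\end{proof}

\begin{lm}\label{bertini}
Let $\mathcal V\subset\pp I_m(B\cup\Pi)$ be an irreducible closed subvariety of dimension $\gtrsim q$. For general $F\in\mathcal V$, the scheme $\Sing_B(F)$ is a divisor of small degree.
\end{lm}
\begin{proof}
The specialization of $\mathcal V$ has small codimension in $\pp U$. Let $F^\circ$ be a general point of one of its components, and put $e_Y=\deg\Sing_Y(F^\circ)\leq\infty$.

Fix a group, and fix divisors of degree at most $b$ on its blocks, with total degree $e$. By Lemmas~\ref{pair} and~\ref{post}, the forms singular along these divisors have codimension $\gtrsim2e$ in $U$. The divisors depend on $e$ parameters, so such divisors can exist for $F^\circ$ only if $e$ is small. Summing over the groups, we find that $\sum_Y\min(e_Y,b)$ is small.

Lift $F^\circ$ to $F\in\mathcal V$. A general partial derivative of $F$ has $(m-1)d_B$ zeros on $B$. If $e_Y<b$, then $(m-1)rb-e_Y$ of them specialize to points of $Y\smallsetminus\Gamma_Y$ where $dF^\circ\neq0$. These are not singular points of $F$. Hence $\deg\Sing_B(F)\lesssim mr\sum_Y\min(e_Y,b)$, and we conclude by semicontinuity.
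\end{proof}

\begin{lm}\label{vanish}
Let $D$ be an effective divisor of degree at most $p^2q$ on $B$.
\begin{enumerate}
\item We have $H^1(N_B(-D))=0$. The same holds with $C$ in place of $B$.
\item If $W\subset I_m(B\cup\Pi)$ has dimension $\gtrsim q$, then
\[H^0(N_B(-D))\otimes W\to H^0\big(\oo_B(m)(-D-\Sing_B(W))\big)\]
is surjective.
\end{enumerate}
\end{lm}
\begin{proof}
If the first assertion fails, there is a nonzero section $\Omega$ of $K_B(D)\otimes N_B^\vee$. If the second fails, Remark~\ref{wedge} gives a nonzero section $\Omega$ of $K_B(D)\otimes\wedge^2(N_B\otimes W)^\vee(m)$ with $\Omega\wedge\theta=0$. We regard $\Omega$ as a tuple of sections of $K_B(D)\otimes\oo_B(h)$, with $h=-1$ and $h=m-2$ respectively.

Specialize $X$ to $X^\circ$, and let $D_Y$ be the part of the limit of $D$ lying on $Y\smallsetminus\Gamma_Y$. Call a block $Y$ \emph{bad} if $\deg D_Y>k$. In the second case, use a basis of $W$ which specializes to a basis of its limit $W^\circ\subset U$, and also call $Y$ bad if the image of $W^\circ$ in $Q_{Y,Y'}$ has codimension greater than $q_0$. By Lemma~\ref{post}, the number of blocks of the latter kind, multiplied by $q_0$, is small. For the other blocks, Lemma~\ref{pair} shows that $W^\circ\to H^0(N_Y^\vee(m))$ has cokernel of dimension at most $(r+1)q_0\leq k$.

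Let $n_x\in\zz$ be the order of pole of the leading term $\Omega_Y$ at $x\in\Gamma_Y$, as a tuple of sections of $K_Y(h)$. If $Y$ is not bad, Lemma~\ref{block} forces $\sum n_x>k$. Let $\sigma$ be a general linear combination of the entries of $\Omega$, and put $\delta=\deg K_Y(h)$. The number of zeros of $\sigma$ specializing to $Y\smallsetminus\Gamma_Y$ is then
\[\delta+\deg D_Y+\sum n_x\geq\delta+k.\]
On the other hand, $\sigma$ has $2g_B-2+hd_B+\deg D\approx J\delta+\deg D$ zeros in all. Since $0<\delta+k\leq p^7k$, we obtain
\[Jk\lesssim(\delta+k)\cdot\#\{\text{bad blocks}\}+\deg D\lesssim(p^7+1)\deg D\leq Jk/p^2.\]
This is impossible, because $Jk\geq g/p^7$. The proof for $C$ is the same, as $C$ also specializes to $X^\circ$.
\end{proof}

\section{The Infinitesimal Argument}\label{final}

We can now determine the image of \eqref{diff}. We keep the assumptions of Section~\ref{combs}, and $\Pi$ is again a set of $\max(0,\Delta-r)$ very general points.

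\begin{prop}\label{key}
Let $0\neq F\in I_m(C\cup\Pi)$. Then $\Sigma=\Sing_C(F)$ is a divisor of degree at most $M/p^{30}$, we have $H^1(N_C(-\Sigma))=0$, and the image of \eqref{diff} contains $H^0(\oo_C(m)(-\Sigma))$.
\end{prop}
\begin{proof}
Specialize $(C,[\tau_1],\dots,[\tau_q])$ to the point $(X,\xi)$ of Section~\ref{smooth}. Let $\kappa$ be the algebraic closure of the residue field, and let $\bar F\in I_m(B\cup\Pi)$ be the limit of $F$.

\medskip\noindent\textit{Step 1: $\Sing_B(\bar F)$ is small.}
Let $\mathcal V$ be the locus of $[\bar F]$ over the algebraic closure of the field of definition of $X$. Suppose $\bar F$ is singular at exactly $j$ crossing points. Since $F$ vanishes at the two points defining $\tau_i$, we have $d\bar F(\xi_i)=0$ at the $i$th crossing point. At $q-j$ crossing points this is a nontrivial linear condition on $\xi_i$. So \eqref{tr} gives $\dim\mathcal V\gtrsim q-j$.

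All members of $\mathcal V$ are singular at the same $j$ points, so Lemma~\ref{post} gives $\dim\mathcal V\lesssim q-2j$. Hence $j$ is small and $\dim\mathcal V\gtrsim q$. By Lemma~\ref{bertini}, $\bar\Sigma:=\Sing_B(\bar F)$ is a divisor of small degree. In particular $\Sigma$ is a divisor.

For general $z_1,z_2\in\cc^{r+1}$, let $F_i=dF(z_i)$ be the corresponding partial derivatives. Write
\[\operatorname{div}_CF_i=\Sigma+Z_i\qquad\text{and}\qquad\operatorname{div}_B\bar F_i=\bar\Sigma+\bar Z_i.\]
The divisors $\Sigma,Z_1,Z_2$ are pairwise disjoint, and so are $\bar\Sigma,\bar Z_1,\bar Z_2$. The $\bar Z_i$ also avoid the nodes of $X$. Let $Z_1'\leq Z_1$ be the part specializing to $\bar Z_1$, and put $D=\Sigma+Z_1-Z_1'$. Then
\[\deg\Sigma\leq\deg D=(m-1)(d-d_B)+\deg\bar\Sigma,\]
which is small. Together with Lemma~\ref{vanish}, this proves the first two assertions.

\medskip\noindent\textit{Step 2: A residue formula.}
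Suppose the last assertion fails. Then some functional $\lambda$ kills the image of \eqref{diff} but not $H^0(\oo_C(m)(-\Sigma))$. Let $\mathcal E$ be the kernel of $dF\colon N_C\to\oo_C(m)$. By Remark~\ref{wedge}, the restriction of $\lambda$ to $H^0(\oo_C(m)(-\Sigma))$ is the composite of the coboundary map with some nonzero $\omega\in H^0(K_C\otimes\mathcal E^\vee)=H^1(\mathcal E)^\vee$.

A section $\phi$ of $\oo_C(m)(-\Sigma)$ lifts to the section $\phi z_i/F_i$ of $N_C$ away from $Z_i$. So, up to sign,
\begin{equation}\label{res}
\lambda(\phi)=\sum_{x\in Z_1}\operatorname{Res}_x(\phi\mu),\qquad\text{where}\quad\mu=\omega\left(\frac{z_1}{F_1}-\frac{z_2}{F_2}\right).
\end{equation}
Let $\omega_i$ be the rational section of $K_C\otimes N_C^\vee$ which lifts $\omega$ and kills $z_i$. Then $\Omega=\omega_1\wedge dF=\omega_2\wedge dF$ is a nonzero tuple of regular sections of $K_C(m-2)$, and
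\begin{equation}\label{rel}
F_i\omega_i=-\iota_{z_i}\Omega,\qquad F_1F_2\mu=\Omega(z_1,z_2),\qquad\omega_2-\omega_1=\mu\,dF.
\end{equation}
Rescale $\lambda$ and $\omega$ so that $\Omega$ restricts to its leading term $\bar\Omega\neq0$ on $B$. By \eqref{rel}, $\omega_i$ and $\mu$ restrict to rational sections $\bar\omega_i$ and $\bar\mu$ satisfying the same relations. The poles of $\bar\Omega$, as a tuple of sections of $K_B(m-2)$, lie over the nodes of $X$. By Lemma~\ref{poles}, applied to the relative dualizing sheaf twisted by $\oo(m-2)$, there are at most $2(g-g_B)+(m-2)(d-d_B)$ of them. This number is small.

Define a functional on $H^0(\oo_B(m))$ by
\[\bar\lambda(\phi)=\sum_{x\in\bar Z_1}\operatorname{Res}_x(\phi\bar\mu).\]
For $G\in I_m(D)$ we have $\lambda(G|_C)=0$, and only the points of $Z_1'$ contribute to \eqref{res}. The sum of these residues commutes with specialization. Therefore $\bar\lambda$ kills the limit $W_0\subset R_m\otimes\kappa$ of $I_m(D)$.

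\medskip\noindent\textit{Step 3: $\bar\lambda$ is supported on a divisor of degree $\approx2q$.}
The subspace $W_0$ has small codimension. Curvilinear schemes of length $\deg D$ depend on $r\deg D$ parameters, so $W_0$ is defined over a subfield of $\kappa$ of small transcendence degree. Let $\kappa_0$ be generated by this subfield and the coordinates of the crossing points of $f(B)$; thus $\trdeg\kappa_0\lesssim rq$.

By Remark~\ref{ks} and \eqref{trb}, the derivations of $\kappa$ over $\kappa_0$ give a subspace
\[T\subset H^0(N_B(-D_\times))\qquad\text{with}\qquad\dim T\gtrsim\chi-2(r-1)q.\]
By Lemma~\ref{vanish} and Riemann--Roch, $h^0(N_B(-D_\times))\lesssim\chi-2(r-1)q$. So $T$ has small codimension.

If $G\in W_0\cap I_m(B\cup\Pi)$ and $\partial$ is such a derivation, then $\partial G\in W_0$. Hence $\bar\lambda(dG(v_\partial))=0$ by \eqref{der}. It follows from \eqref{ib} that
\[W=\{G\in W_0\cap I_m(B\cup\Pi):\bar\lambda(dG(v))=0\text{ for all }v\in H^0(N_B(-D_\times))\}\]
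has dimension $\gtrsim q$. Put $E=D_\times+\Sing_B(W)$. By Lemma~\ref{bertini} we have $\deg E\approx2q$, and by Lemma~\ref{vanish} the functional $\bar\lambda$ kills $H^0(\oo_B(m)(-E))$.

\medskip\noindent\textit{Step 4: The contradiction.}
By Step 3, $\bar\lambda$ is also given by residues against principal parts with poles bounded by $E$. By Serre duality, there is thus a rational section $\beta$ of $K_B(-m)$ such that the poles of $\beta-\bar\mu$ along $\bar Z_1$, and the poles of $\beta$ away from $\bar Z_1$, are bounded by $E$. Consider the rational section
\[\omega'=\bar\omega_1+\beta\,d\bar F=\bar\omega_2+(\beta-\bar\mu)\,d\bar F\]
of $K_B\otimes N_B^\vee$. It is nonzero, since $\omega'\wedge d\bar F=\bar\Omega$. Use the first expression away from $\bar Z_1$ and the second along $\bar Z_1$. By \eqref{rel}, the polar divisor of $\omega'$ is at most the sum of $E$, $\bar\Sigma$, and the polar divisor of $\bar\Omega$. This sum has degree $\approx2q$, which contradicts the first part of Lemma~\ref{vanish}.
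\end{proof}

We now drop assumption \eqref{range}, and suppose instead that $r\geq K$, $g\geq r^K$, and $0\leq\rho\leq\sqrt g$. Then $3g/4\leq d\leq g$, so that $g/2\leq md+1-g\leq mg$ for all $m\geq2$. Whenever $g\leq p^3M$ and $m\leq r$, we have $r^K\leq(2r)^{m+3}$. So $\min(m,r)\geq K/2-3$ for every $m$ satisfying \eqref{range}, and the preceding results apply to such $m$ when $K$ is large.

\begin{lm}\label{far}
Let $C$ be the generic member of an irreducible invariant family of smooth nondegenerate curves of degree $d$ dominating $M_g$. If $g>p^3M$, then $I_m(C)=0$.
\end{lm}
\begin{proof}
Let $m'>m$ be minimal with $g\leq(p')^3M'$, where primes denote the quantities attached to $m'$. Minimality gives $g\geq p'M'$. So \eqref{range} holds for $m'$, and $\Delta'\leq M'-g/2\leq-M'$. By Corollary~\ref{delta}, $I_{m'}(C)=0$. Hence $I_m(C)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
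As $\Sigma_m(C)$ is a determinantal locus, its components have dimension at least $\rho-1-|\Delta|$. Suppose that for the general curve one of them has larger dimension. All the linear series are very ample, so we obtain an irreducible invariant family $Z$ of smooth nondegenerate curves which dominates $M_g$, with
\[\dim Z=\chi-c,\qquad c\leq\min(\rho,|\Delta|),\]
and whose generic member $C$ is not of maximal rank in degree $m$.

By Lemma~\ref{far}, $g\leq p^3M$. Suppose $g<M/p^3$, so that $\nu_m$ is not surjective. Let $m'<m$ be maximal with $g\geq M'/(p')^3$. Then $g\leq M'/(p')^2$, so \eqref{range} holds for $m'$ and $\Delta'\geq r$. By the base point free pencil trick, $R_1\otimes H^0(\oo_C(j))\to H^0(\oo_C(j+1))$ is surjective for $j\geq3$. So $\nu_{m'}$ is not surjective either. Replacing $m$ by $m'$, we may assume \eqref{range}.

Let $\mathcal C$ be the dual of the cokernel of $\nu_m$. By the Gieseker--Petri theorem $h^0(N_C)=\chi$, so the derivations of $\cc(Z)$ span a subspace $T_Z\subset H^0(N_C)$ of codimension $c$. By \eqref{der}, we have a bilinear map
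\[I_m(C\cup\Pi)\times\mathcal C\to(H^0(N_C)/T_Z)^\vee,\qquad(F,\lambda)\mapsto\lambda\circ dF.\]
Both factors are nonzero, and their dimensions add up to at least $\min(|\Delta|,r)+2\geq c+2$. Now $c$ divisors of type $(1,1)$ on a product of two projective spaces of total dimension at least $c$ have a common point. So there are nonzero $F$ and $\lambda$ with $\lambda\circ dF=0$.

This $\lambda$ kills the image of \eqref{diff}. By Proposition~\ref{key}, it kills $H^0(\oo_C(m)(-\Sigma))$, where $\Sigma=\Sing_C(F)$. It also kills $R_m$, so $\Sigma$ fails to impose independent conditions on $R_m$. But Proposition~\ref{key} shows that $\Sigma$ satisfies the hypotheses of Proposition~\ref{indep}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{petri}]
Since $\Delta\leq0$, we have $g\geq M/p^3$. By Lemma~\ref{far} we may therefore assume \eqref{range}; note that $\Pi$ is empty. Let $\mathcal H$ be the Hilbert scheme of smooth nondegenerate curves of degree $d$ lying over a small open subset of $M_g$. It is smooth of dimension $\chi$. The incidence scheme in $\mathcal H\times\pp R_m$ is the zero locus of a section of a vector bundle of rank $md+1-g$, and the differential of this section is \eqref{diff}.

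Consider the locus where \eqref{diff} is not surjective and $F$ is smooth along the curve. By Proposition~\ref{key} it does not dominate $M_g$. If $\rho<r-2$, Propositions~\ref{key} and~\ref{indep} give the same conclusion with no condition on $F$. After shrinking the open subset of $M_g$, the incidence scheme is thus smooth of dimension $\chi-1+\Delta$ at all the points in question. Applying generic smoothness to its map to $M_g$, and dividing by $\PGL_{r+1}$, completes the proof.
\end{proof}

\end{document}
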